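# A short proof of the pro-$\Sigma$ birational anabelian conjecture for curves over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Saïdi and Tamagawa's refinement of Uchida's theorem on Galois groups of global function fields. The proof uses only one prime number different from the characteristic, so it also removes both of their hypotheses on the set of primes.

§0. Introduction

Part I.

§1. Preliminaries on Function Fields and Their Galois Groups

§2. The Reciprocity Law Attached to an Isomorphism of Galois Groups

Part II.

§3. Approximation by Rational Functions of Small Degree

§4. The Main Theorem

## §0. Introduction

All curves in this paper are proper, smooth and geometrically connected. Consider a curve $X$, with function field $K$, over a finite field $k$ of characteristic $p$. Given a set $\Sigma$ of prime numbers, let $\tilde K$ be the maximal pro-$\Sigma$ Galois extension of $K\bar k$. The *geometrically pro-$\Sigma$ Galois group* of $K$ is $G_K^{(\Sigma)}=\operatorname{Gal}(\tilde K/K)$. It is an extension

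$$1\to \operatorname{Gal}(\tilde K/K\bar k)\to G_K^{(\Sigma)}\xrightarrow{\ \mathrm{pr}\ } G_k\to 1 .$$

Let $Y$ be a second curve, with function field $L$, over a finite field $l$. Form $\tilde K$ and $\tilde L$ using sets of primes $\Sigma_X$ and $\Sigma_Y$, respectively. An isomorphism of profinite groups $\sigma:G_K^{(\Sigma_X)}\xrightarrow{\sim}G_L^{(\Sigma_Y)}$ is said to *arise from* a commutative diagram of fields

$$\begin{array}{ccc}\tilde L&\xrightarrow{\ \sim\ }&\tilde K\\ \cup&&\cup\\ L&\xrightarrow{\ \sim\ }&K\end{array}\tag{0.1}$$

if $\sigma(\gamma)=\beta^{-1}\gamma\beta$ for all $\gamma$, where $\beta$ is the upper arrow. The starting point of the subject is the following result of [Uchida].

**Theorem A (Uchida).** *If $\Sigma_X$ and $\Sigma_Y$ consist of all primes, then every isomorphism $\sigma$ arises from a unique diagram (0.1).*

Saïdi and Tamagawa showed that the characteristic may be omitted from the two sets (cf. [Saïdi-Tamagawa1], and [Saïdi-Tamagawa2] for a second proof). They then allowed further primes to be omitted, subject to two conditions. Write $\Sigma'$ for the complement of $\Sigma$.

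- $\Sigma$ is *$k$-large* if the cyclotomic character $G_k\to\prod_{r\in\Sigma'\setminus\{p\}}\mathbb Z_r^\times$ has nontrivial kernel.
- $\Sigma$ satisfies $(\epsilon_X)$ if every finite extension of $k$ lies in an algebraic extension $k''$ with $2\,\sharp(J_X(k'')\{\Sigma'\})<\sharp(k'')$. Here $J_X$ is the Jacobian and $\{\Sigma'\}$ denotes the $\Sigma'$-primary part.

**Theorem B ([Saïdi-Tamagawa4], Theorem 4.1).** *If $\Sigma_X$ is $k$-large and satisfies $(\epsilon_X)$, then every isomorphism $\sigma$ arises from a unique diagram (0.1).*

Their proof recovers, by class field theory, a finite index subgroup of $K^\times$ modulo $\Sigma'$-primary constants. It then uses the two hypotheses to show that the index is one and that projective lines are preserved, and it ends with the fundamental theorem of projective geometry. They left the following open (cf. the Note in [Saïdi-Tamagawa4], §0, and [Saïdi-Tamagawa5], Remark 0.3 (ii)).

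**Question.** Is $(\epsilon_X)$ needed? Does Theorem B hold when $\Sigma_X$ consists of a single prime $\ell\neq p$?

The purpose of this paper is to give a simpler proof of Theorem B. This proof also answers both parts of the Question.

**Theorem C.** *If $\Sigma_X$ contains a prime different from $p$, then every isomorphism $\sigma$ arises from a unique diagram (0.1).*

**Note.** Theorem C contains Theorem B. Indeed, $\bar k$ is generated by roots of unity of order prime to $p$, so no subset of $\{p\}$ is $k$-large.

*Strategy of Proof.* Fix a prime $\ell\in\Sigma_X\setminus\{p\}$.

*Step 1.* The known characterization of decomposition groups gives a bijection $\phi:X(\bar k)\to Y(\bar l)$.

*Step 2.* We transport Kummer classes by $\sigma$ and apply Weil reciprocity. After a suitable identification of $\bar k$ with $\bar l$, this yields

$$f(\phi^{-1}\operatorname{div}g)^{M}=g(\phi\operatorname{div}f)^{eM}$$

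for functions $f$ on $X$ and $g$ on $Y$ defined over a field with $Q$ elements. Here $e$ is a fixed positive integer, and $M$ is the prime-to-$\ell$ part of $Q-1$. The ratio $M/Q$ can be made arbitrarily small.

*Step 3.* We let $f$ and $g$ move in pencils. The left side then has degree $O(M)$ in the parameter of $f$, and the right side has degree $O(M)$ in the parameter of $g$. Lagrange interpolation and elimination show that, for each rational function $t$ on $X$, the function $t\circ\phi^{-1}$ agrees at most rational points of $Y$ with a rational function of degree $o(Q)$.

*Step 4.* Such a rational function is unique, so it depends additively and multiplicatively on $t$. This produces field embeddings. In genus at least two they are isomorphisms up to Frobenius, and these isomorphisms stabilize to the one we want.

Step 1 is the local theory of Neukirch and Uchida, which we quote from [Saïdi-Tamagawa3], as does [Saïdi-Tamagawa4]. It is the only anabelian result we use. Recovering $\sharp(k)$ by counting points, transporting Kummer classes, and comparing inertia groups through the degree formula are standard devices of the subject.

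The idea of treating a power residue symbol as a polynomial of small degree comes from the theorem of [Carlitz] and [McConnel] on permutations of a finite field that preserve a character of differences (cf. also [Bruen-Levinger] and [Lenstra]). That theorem is a genus zero prototype of Steps 3 and 4. Playing rows against columns in a table of low degree functions is familiar from low degree testing (cf., e.g., [Polishchuk-Spielman]). As far as we know, combining these ideas with Weil reciprocity to reconstruct a curve is new.

Reconstruction from the whole group of points of a (generalized) Jacobian is treated in [Zilber], [Castle–Dan-Cohen–Hasson] and [Yamaguchi]. For related questions on number fields, see [Karshon-Shusterman]. None of these results is needed here.

Part I contains the Galois theory: §1 collects standard facts, and §2 carries out Steps 1 and 2. Part II reconstructs the field: §3 carries out Step 3, and §4 carries out Step 4 and proves Theorem C.

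# Part I

In this part we derive from $\sigma$ a bijection between points and one identity that it satisfies.

## §1. Preliminaries on Function Fields and Their Galois Groups

Let $X$, $K$, $k$, $\Sigma$ be as in §0. Write $q=\sharp(k)$, let $k_n\subset\bar k$ be the extension of degree $n$, and let $\varphi_k\in G_k$ be the $q$-th power map. Set

$$\overline K=K\bar k,\qquad \Pi_K=G_K^{(\Sigma)},\qquad \Delta_K=\operatorname{Gal}(\tilde K/\overline K).$$

The group $\Pi_K$ acts on the set $\tilde X^{\mathrm{cl}}$ of places of $\tilde K$. The quotient by $\Pi_K$ is the set of closed points of $X$. The quotient by $\Delta_K$ is the $G_k$-set $X(\bar k)$ of places of $\overline K$. The stabilizer of $\tilde x\in\tilde X^{\mathrm{cl}}$ is its decomposition group $D_{\tilde x}$, and $I_{\tilde x}=D_{\tilde x}\cap\Delta_K$ is its inertia group.

Divisors are integral combinations of points of $X(\bar k)$. If $f\in\overline K^\times$ is a unit on the support of $D=\sum n_x x$, put $f(D)=\prod f(x)^{n_x}$. For nonconstant $f$, we write $\deg f$ for its degree as a map to $\mathbb P^1$, and $f^*(c)$ for its fiber over $c$, counted with multiplicity. Constants have degree $0$. The degree of a sum, product or quotient of two functions is at most the sum of their degrees.

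**Proposition 1.1** (Decomposition Groups; [Saïdi-Tamagawa3], Proposition 1.5 (ii) and Remark 1.2 (i)). *Let $\ell\in\Sigma\setminus\{p\}$. Consider the closed subgroups $D\subset\Pi_K$ such that $\dim H^2(D',\mathbb F_\ell)=1$ for all sufficiently small open subgroups $D'\subset D$. Then $\tilde x\mapsto D_{\tilde x}$ is a bijection from $\tilde X^{\mathrm{cl}}$ onto the set of maximal such subgroups.*

**1.2.** *Classical Facts.* Besides weak approximation, Riemann–Roch and the Hurwitz formula (cf. [Stichtenoth]), we use the following.

(i) We have $\sharp X(k_n)=q^n+O(q^{n/2})$. The numbers $\sharp X(k_n)$ determine the zeta function, hence $q$ and the genus (cf. [Stichtenoth], Chapter 5).

(ii) (Weil reciprocity.) If $f,g\in\overline K^\times$ have divisors with disjoint supports, then $f(\operatorname{div}g)=g(\operatorname{div}f)$ (cf. [Serre], Chapitre III, no. 4).

(iii) For a prime $r\ne p$, every continuous homomorphism $\Pi_K\to\mathbb Z_r$ factors through $G_k$. Indeed, the image of inertia at a closed point $x$ is killed by $\sharp k(x)-1$, so it is trivial, and the maximal unramified abelian extension of $K$ is finite over $\overline K$.

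Now let $\ell\in\Sigma\setminus\{p\}$, so that $\tilde K$ contains all $\ell$-power roots of elements of $\overline K$. If $\tilde x$ lies above $x\in X(\bar k)$ and $\varpi\in\overline K$ is a uniformizer at $x$, we have the tame character

$$\omega_{\tilde x}:I_{\tilde x}\to\varprojlim_j\mu_{\ell^j}(\bar k),\qquad \gamma\mapsto\big(\gamma(\varpi^{1/\ell^j})/\varpi^{1/\ell^j}\big)_j .$$

It identifies its target with the maximal pro-$\ell$ quotient of $I_{\tilde x}$, because it does so for the absolute inertia group, of which $I_{\tilde x}$ is a quotient.

Suppose that $q^n-1=NM$, with $N$ a power of $\ell$. Kummer theory gives an isomorphism

$$(Kk_n)^\times/\big((Kk_n)^{\times}\big)^N\xrightarrow{\sim}\operatorname{Hom}\big(\operatorname{Gal}(\tilde K/Kk_n),\mu_N\big),\qquad f\mapsto\kappa_f,$$

where $\kappa_f(\gamma)=\gamma(f^{1/N})/f^{1/N}$.

**Lemma 1.3** (Local Values of Kummer Characters). *Let $f\in(Kk_n)^\times$, and let $\tilde x$ lie above $x\in X(\bar k)$.*

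*(i) On $I_{\tilde x}$, the character $\kappa_f$ is the $\mu_N$-component of $\omega_{\tilde x}^{v_x(f)}$.*

*(ii) Assume $v_x(f)=0$. Let $z$ be the sum of the distinct conjugates of $x$ over $k_n$, and let $d$ be their number. If $\gamma\in D_{\tilde x}$ and $\mathrm{pr}(\gamma)=\varphi_k^{ndw}$ with $w\in\hat{\mathbb Z}$, then $\kappa_f(\gamma)=f(z)^{Mw}$.*

*Proof.* Suppose that $f$ is a unit at $x$, and choose $a\in\bar k$ with $a^N=f(x)$. Reduction at $\tilde x$ gives $\kappa_f(\gamma)=\mathrm{pr}(\gamma)(a)/a$ for $\gamma\in D_{\tilde x}$ fixing $k_n$. This is $1$ on inertia, and (i) follows by writing an arbitrary $f$ as a unit times a power of $\varpi$. For (ii) it is enough to treat $w=1$, where

$$\kappa_f(\gamma)=f(x)^{(q^{nd}-1)/N}=\big(f(x)^{1+q^n+\dots+q^{n(d-1)}}\big)^M=f(z)^M.\qquad\square$$

## §2. The Reciprocity Law Attached to an Isomorphism of Galois Groups

For the rest of the paper we fix an isomorphism

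$$\sigma:\Pi_K=G_K^{(\Sigma_X)}\xrightarrow{\sim}\Pi_L=G_L^{(\Sigma_Y)}$$

and a prime $\ell\in\Sigma_X$ different from $p=\operatorname{char}(k)$.

**Lemma 2.1** (Correspondence between Places). *The prime $\ell$ lies in $\Sigma_Y$ and differs from $\operatorname{char}(l)$. There is a unique bijection $\tilde\phi:\tilde X^{\mathrm{cl}}\to\tilde Y^{\mathrm{cl}}$ with $\sigma(D_{\tilde x})=D_{\tilde\phi(\tilde x)}$ for all $\tilde x$. It satisfies $\tilde\phi(\gamma\tilde x)=\sigma(\gamma)\tilde\phi(\tilde x)$.*

*Proof.* By Proposition 1.1 for $K$, the group $\Pi_L$ has a closed subgroup $D$ with $H^2(D,\mathbb F_\ell)\neq0$. If $\ell\notin\Sigma_Y$, then the $\ell$-Sylow subgroups of $\Pi_L$ are isomorphic to $\mathbb Z_\ell$, and no such $D$ exists. If $\ell=\operatorname{char}(l)\in\Sigma_Y$, then the Artin–Schreier sequence $0\to\mathbb F_\ell\to\tilde L\to\tilde L\to0$ is exact. As $H^i(D,\tilde L)=0$ for $i>0$, again no such $D$ exists.

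Thus Proposition 1.1 applies to both groups with the same $\ell$, and gives $\tilde\phi$. The last assertion follows from $D_{\gamma\tilde x}=\gamma D_{\tilde x}\gamma^{-1}$. $\square$

**Lemma 2.2** (Invariance of the Geometric Subgroup). *We have $\sigma(\Delta_K)=\Delta_L$.*

*Proof.* For a prime $r$, let $\chi_r:\Pi_K\twoheadrightarrow\mathbb Z_r$ be the $r$-component of $\mathrm{pr}\circ\sigma:\Pi_K\to G_l\simeq\hat{\mathbb Z}$. By Lemma 2.1 our assumptions are symmetric in $K$ and $L$, so it suffices to prove that each $\chi_r$ factors through $G_k$. For $r\neq p$ this is 1.2 (iii).

Let $x\mapsto y$ be the bijection between closed points induced by $\tilde\phi$. For $\tilde x$ above $x$ we have $\chi_r(D_{\tilde x})=\deg(y)\mathbb Z_r$ for every $r$. For $r\neq p$ this group also equals $\deg(x)\mathbb Z_r$. Hence, if $\deg(x)$ is a power of $p$, then so is $\deg(y)$.

Let $K'/K$ be the cyclic extension of degree $p^j$ cut out by $\chi_p\bmod p^j$. Let $k'$ be its constant field and $X'$ the normalization of $X$ in $K'$, viewed as a $k$-scheme. A closed point $x$ splits completely in $K'$ exactly when $p^j\mid\deg(y)$. Since $Y$ has finitely many points of degree less than $p^j$, all but finitely many $x$ of $p$-power degree split completely. Letting $n$ run through the powers of $p$, we obtain from 1.2 (i)

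$$p^j(1+o(1))\,q^n\le\sharp X'(k_n)\le[k':k](1+o(1))\,q^n .$$

So $[k':k]\geq p^j$, that is, $K'=Kk'$. As $j$ is arbitrary, $\chi_p$ factors through $G_k$. $\square$

It follows that $\sigma(I_{\tilde x})=I_{\tilde\phi(\tilde x)}$, and that $\sigma$ induces an isomorphism $G_k\xrightarrow{\sim}G_l$. The latter sends $\varphi_k$ to $\varphi_l^{\,w}$ for some $w\in\hat{\mathbb Z}^\times$, which we shall not need to determine.

**Lemma 2.3** (Correspondence between Geometric Points). *The map $\tilde\phi$ induces a bijection $\phi:X(\bar k)\to Y(\bar l)$ which, for each $n$, carries $G_{k_n}$-orbits onto $G_{l_n}$-orbits. Moreover $\sharp(k)=\sharp(l)$, and $X$ and $Y$ have the same genus.*

*Proof.* Passing to the quotients by $\Delta_K$ and $\Delta_L$ gives a bijection $\phi$ that is equivariant for $G_k\xrightarrow{\sim}G_l$. This isomorphism matches the unique open subgroups of index $n$. In particular $\sharp X(k_n)=\sharp Y(l_n)$ for all $n$, and 1.2 (i) applies. $\square$

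We extend $\phi$ linearly to divisors. We do not claim at this stage that it preserves principal divisors, and the next statement does not require this.

**Proposition 2.4** (Reciprocity). *There exist a field isomorphism $\iota:\bar k\xrightarrow{\sim}\bar l$ and an integer $e>0$ with the following property. Let $q^n-1=NM$, with $N$ a power of $\ell$. Let $f\in(Kk_n)^\times$ and $g\in(Ll_n)^\times$ be such that $\phi(\operatorname{div}f)$ and $\operatorname{div}g$ have disjoint supports. Then*

$$\iota\big(f(\phi^{-1}\operatorname{div}g)\big)^{M}=g(\phi\operatorname{div}f)^{eM}.\tag{2.1}$$

*Proof.* We first identify $\bar k$ with $\bar l$ by an arbitrary isomorphism $\iota$, and prove (2.1) with an exponent $e\in\mathbb Z_\ell^\times$. This makes sense: the divisors involved are $k_n$-rational by Lemma 2.3, so the two $M$-th powers lie in $\mu_N$.

For each $x\in X(\bar k)$ choose $\tilde x$ above it. Both $\omega_{\tilde x}$ and $\omega_{\tilde\phi(\tilde x)}\circ\sigma$ give the maximal pro-$\ell$ quotient of $I_{\tilde x}$. Hence

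$$\omega_{\tilde x}=(\omega_{\tilde\phi(\tilde x)}\circ\sigma)^{\lambda_x}\quad\text{for some }\lambda_x\in\mathbb Z_\ell^\times .$$

For $f\in(Kk_n)^\times$, Kummer theory provides $f'\in(Ll_n)^\times$, unique up to $N$-th powers, with $\kappa_{f'}\circ\sigma=\kappa_f$. By Lemma 1.3 (i),

$$v_{\phi(x)}(f')\equiv\lambda_x\,v_x(f)\pmod N\quad\text{for all }x.\tag{2.2}$$

*Step 1. The unit $\lambda=\lambda_x$ does not depend on $x$.* Let $x_1,x_2\in X(\bar k)$, and let $N$ be any power of $\ell$. As $J_X(\bar k)$ is divisible, some $f\in\overline K^\times$ has $\operatorname{div}f\equiv x_1-x_2\pmod N$. Choose $n$ with $f\in Kk_n$ and $N\mid q^n-1$. Summing (2.2) over $x$ gives $0\equiv\lambda_{x_1}-\lambda_{x_2}\pmod N$. Since $N$ is arbitrary, $\lambda_{x_1}=\lambda_{x_2}$.

*Step 2. Formula (2.1) holds with $e=\lambda w\in\mathbb Z_\ell^\times$.* Let $f,g$ be as in the statement, and choose an integer $a\equiv\lambda\pmod N$. By (2.2),

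$$\operatorname{div}f'=a\,\phi(\operatorname{div}f)+NE$$

for an $l_n$-rational divisor $E$. By weak approximation we may multiply $f'$ by an $N$-th power so that $E$ avoids the support of $\operatorname{div}g$.

Let $z$ be a $G_{k_n}$-orbit, of size $d$, in the support of $\phi^{-1}\operatorname{div}g$. Take $\tilde x$ above a point of $z$, and $\gamma\in D_{\tilde x}$ with $\mathrm{pr}(\gamma)=\varphi_k^{nd}$. Then $\sigma(\gamma)\in D_{\tilde\phi(\tilde x)}$ has image $\varphi_l^{ndw}$. Lemma 1.3 (ii) turns the equality $\kappa_f(\gamma)=\kappa_{f'}(\sigma(\gamma))$ into $f(z)^M=f'(\phi z)^{Mw}$. Taking the product over the orbits, with multiplicities, and applying Weil reciprocity on $Y$, we find

$$f(\phi^{-1}\operatorname{div}g)^M=f'(\operatorname{div}g)^{Mw}=g(\operatorname{div}f')^{Mw}=g(\phi\operatorname{div}f)^{M\lambda w}.$$

The last equality holds because $g(E)\in l_n^\times$ is killed by $NM$.

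*Step 3. The exponent can be made a positive integer.* Let $\chi:\operatorname{Gal}(\bar k/\mathbb F_p)\to\mathbb Z_\ell^\times$ be the cyclotomic character. Replacing $\iota$ by $\iota\circ\delta$ raises the left side of (2.1) to the power $\chi(\delta)$, and so replaces $e$ by $e\chi(\delta)$. The image of $\chi$ is a closed subgroup containing $p$. It is therefore infinite, hence open in $\mathbb Z_\ell^\times$. So the coset $e\cdot\operatorname{Im}\chi$ contains a positive integer. $\square$

# Part II

In this part we show that (2.1) forces $\phi$ to come from an isomorphism of fields, and we deduce the main theorem.

## §3. Approximation by Rational Functions of Small Degree

Identify $\bar k$ with $\bar l$ by the isomorphism $\iota$ of Proposition 2.4. Set $F_n=k_{n!}$ and $Q_n=\sharp(F_n)$, and let $M_n$ be the prime-to-$\ell$ part of $Q_n-1$. The fields $F_n$ increase and exhaust $\bar k$, so the $\ell$-part of $Q_n-1$ tends to infinity. Thus

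$$M_n=o(Q_n),\qquad p\nmid M_n,\qquad \sharp Y(F_n)\sim Q_n .$$

**Definition 3.1.** Let $\theta$ be a $\bar k$-valued function defined on all but finitely many points of $Y(\bar k)$. An *approximation* of $\theta$ is a sequence $h_n\in\overline L$, given for $n\gg0$, such that

- $\deg h_n=o(Q_n)$, and
- $h_n(y)=\theta(y)$ for all but $o(Q_n)$ points $y\in Y(F_n)$.

It is *exact at* a point $y_0$ if $h_n(y_0)=\theta(y_0)$ for $n\gg0$.

Sums and products of approximations are approximations of the sums and products, and exactness at $y_0$ is preserved. Moreover, *two approximations of the same function coincide for $n\gg0$*. Indeed, their difference has degree $o(Q_n)$ and at least $(1-o(1))Q_n$ zeros.

Let $t\in\overline K$ be nonconstant, and put

$$\theta=t\circ\phi^{-1}:Y(\bar k)\to\mathbb P^1(\bar k).$$

This map is surjective with finite fibers. We first approximate the symmetric functions of $\theta$ along the fibers of a pencil on $Y$.

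Let $u\in\overline L$ have degree $d>0$ and no pole in $\theta^{-1}(\infty)$. Put $B=u(\theta^{-1}(\infty))$, a finite subset of $\bar k$. For $b\in\mathbb P^1(\bar k)\setminus B$, define

$$P_b(T)=\prod_{y\in u^*(b)}\big(T-\theta(y)\big)=T^d+a_1(b)T^{d-1}+\dots+a_d(b).$$

**Lemma 3.2** (Interpolation). *Each function $a_i\circ u$ has an approximation that is exact at every $y$ with $u(y)\notin B\cup\{\infty\}$.*

*Proof.* Symmetrically, put $C=\theta(u^{-1}(\infty))\subset\bar k$, and for $c\in\mathbb P^1(\bar k)\setminus C$ define

$$R_c(U)=\prod_{x\in t^*(c)}\big(U-u(\phi(x))\big).$$

The sets $B$ and $C$ are the sets of roots of $R_\infty$ and $P_\infty$, respectively.

Take $n$ so large that $t$ and $u$ are defined over $F_n$, and write $M=M_n$. For all $b\in F_n\setminus B$ and $c\in F_n\setminus C$ we have

$$\left(\frac{P_b(c)}{P_\infty(c)}\right)^{M}=\left(\frac{R_c(b)}{R_\infty(b)}\right)^{eM}.\tag{3.1}$$

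Indeed, if some point $y$ has $\theta(y)=c$ and $u(y)=b$, then both sides vanish, since $e>0$. Otherwise $f=c-t$ and $g=b-u$ satisfy the disjointness condition of Proposition 2.4, and (3.1) is (2.1).

For $n\gg0$ we can choose a set $S\subset F_n\setminus C$ with $dM+1$ elements. The polynomial $P_b(T)^M$ has degree $dM$, and (3.1) gives its values on $S$. By Lagrange's formula, for every $b\in F_n\setminus B$,

$$P_b(T)^M=\frac1{R_\infty(b)^{eM}}\sum_{c\in S}R_c(b)^{eM}\,P_\infty(c)^M\prod_{c'\in S\setminus\{c\}}\frac{T-c'}{c-c'} .$$

Thus, as a function of $b\in F_n\setminus B$, each coefficient of $P_b(T)^M$ is a polynomial of degree at most $eM\deg t$ divided by $R_\infty(b)^{eM}$.

On the other hand, for $1\le i\le d$, the coefficient of $T^{dM-i}$ in $P_b(T)^M$ is $Ma_i(b)$ plus a fixed integral combination of products $a_{j_1}(b)\cdots a_{j_s}(b)$ with $s\ge2$ and $j_1+\dots+j_s=i$. Since $p\nmid M$, induction on $i$ gives polynomials $A_{i,n}\in\bar k[U]$ of degree at most $ieM\deg t$ such that

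$$a_i(b)=\frac{A_{i,n}(b)}{R_\infty(b)^{ieM}}\qquad\text{for all }b\in F_n\setminus B .$$

The rational function $A_{i,n}(u)/R_\infty(u)^{ieM}\in\overline L$ has degree $O(M_n)=o(Q_n)$. It agrees with $a_i\circ u$ at every $y\in Y(F_n)$ with $u(y)\notin B\cup\{\infty\}$. As each point of $Y(\bar k)$ lies in $Y(F_n)$ for $n\gg0$, the lemma follows. $\square$

Two pencils suffice to isolate $\theta$ itself.

**Proposition 3.3.** *For every $t\in\overline K$, the function $\theta=t\circ\phi^{-1}$ has an approximation, which is exact at every point where $\theta$ is finite.*

*Proof.* We may assume that $t$ is nonconstant. Fix $y_0$ with $c_0=\theta(y_0)\neq\infty$. By the uniqueness of approximations, it suffices to find one that is exact at $y_0$.

By weak approximation, choose $u\in\overline L$ that vanishes at $y_0$ and is a unit at every point of $\theta^{-1}(\infty)$. Then $0\notin B$, and $P_0(c_0)=0$. Next choose $u'\in\overline L$ that has a simple zero at $y_0$ and is a unit at every other point of the finite set

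$$\theta^{-1}\big(\{\infty\}\cup\{\text{roots of }P_0\}\big).$$

Let $B'$ and $P'_b$ be the set and the polynomials attached to $u'$. Then $0\notin B'$, and $P'_0$ is the product of $T-c_0$ and a polynomial prime to $P_0$. Hence

$$\gcd(P_0,P'_0)=T-c_0.\tag{3.2}$$

Let $V$ be the set of $y$ with $\theta(y)\ne\infty$, $u(y)\notin B\cup\{\infty\}$ and $u'(y)\notin B'\cup\{\infty\}$. It contains $y_0$ and has finite complement. Let $\mathcal A$ be the $\bar k$-algebra of functions $V\to\bar k$ that have an approximation exact at $y_0$. Let $\mathfrak m\subset\mathcal A$ be the ideal of those vanishing at $y_0$. By Lemma 3.2, the families $y\mapsto P_{u(y)}$ and $y\mapsto P'_{u'(y)}$ define monic polynomials $P,P'\in\mathcal A[T]$.

The cokernel $\mathcal C$ of $\mathcal A\to\mathcal A[T]/(P,P')$ is a finitely generated $\mathcal A$-module, and (3.2) says that $\mathcal C/\mathfrak m\mathcal C=0$. By Nakayama's lemma, some $s\in1+\mathfrak m$ annihilates $\mathcal C$. In particular,

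$$sT-r\in(P,P')\quad\text{for some }r\in\mathcal A.$$

For each $y\in V$, the value $\theta(y)$ is a root of both $P_{u(y)}$ and $P'_{u'(y)}$. Therefore $s\theta=r$ on $V$.

Let $(r_n)$ and $(s_n)$ be approximations of $r$ and $s$. For $n\gg0$ we have $s_n(y_0)=1$, so $s_n$ is nonzero and has only $o(Q_n)$ zeros. Hence $(r_n/s_n)$ is an approximation of $\theta$, exact at $y_0$. $\square$

**Remark 3.4.** The approximations do vary with $n$ in general. Take $X=Y$, and let $\phi$ be the action of a nontrivial element of $G_k$ that fixes all $\ell$-power roots of unity. Then (2.1) holds with $\iota=\mathrm{id}$ and $e=1$. Here $\phi^{-1}$ is a pointwise limit of Frobenius morphisms, but is not itself a $\bar k$-morphism.

## §4. The Main Theorem

**Theorem 4.1.** *Let $K$, $L$ be the function fields of curves $X$, $Y$ over finite fields $k$, $l$. Let $\Sigma_X$, $\Sigma_Y$ be sets of primes such that $\Sigma_X$ contains a prime $\ell\neq\operatorname{char}(k)$. For every isomorphism of profinite groups $\sigma:G_K^{(\Sigma_X)}\xrightarrow{\sim}G_L^{(\Sigma_Y)}$, there is a unique field isomorphism $\tilde\alpha:\tilde K\xrightarrow{\sim}\tilde L$ such that*

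$$\tilde\alpha\circ\gamma=\sigma(\gamma)\circ\tilde\alpha\qquad\text{for all }\gamma\in G_K^{(\Sigma_X)}.$$

*It maps $K$ onto $L$.*

This is Theorem C, with $\tilde\alpha^{-1}$ as the upper arrow of (0.1). In the next two lemmas we keep the identification $\bar k=\bar l$ of §3.

**Lemma 4.2** (Recovering Morphisms). *For $n\gg0$ there are nonconstant $\bar k$-morphisms $\pi_n:Y_{\bar k}\to X_{\bar k}$ such that, for each $y\in Y(\bar k)$, we have $\pi_n(y)=\phi^{-1}(y)$ for all sufficiently large $n$.*

*Proof.* For $f\in\overline K$, let $(f_n)$ be an approximation of $f\circ\phi^{-1}$. By uniqueness, $f\mapsto(f_n)$ is a $\bar k$-algebra homomorphism from $\overline K$ to the ring of sequences in $\overline L$ modulo eventual equality.

Write $\overline K=\bar k(t,t')$, with $t$ nonconstant and $\Phi(t,t')=0$ for an irreducible $\Phi\in\bar k[T,T']$. For $n\gg0$ we have $\Phi(t_n,t'_n)=0$. Also $t_n$ is nonconstant for $n\gg0$, by exactness at two points where $t\circ\phi^{-1}$ takes distinct finite values. The ideal of relations between $t_n$ and $t'_n$ is thus a nonmaximal prime containing $\Phi$, so it equals $(\Phi)$. We obtain a $\bar k$-embedding

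$$\psi_n:\overline K\hookrightarrow\overline L,\qquad t\mapsto t_n,\quad t'\mapsto t'_n .$$

Let $\pi_n$ be the corresponding morphism. Writing any given $f\in\overline K$ as a quotient of polynomials in $t,t'$, we see that $\psi_n(f)=f_n$ for $n\gg0$.

Given $y$, use Riemann–Roch to choose $f\in\overline K$ whose only zero is $\phi^{-1}(y)$. By exactness, $f(\pi_n(y))=f_n(y)=0$ for $n\gg0$. Hence $\pi_n(y)=\phi^{-1}(y)$. $\square$

**Lemma 4.3** (Recovering the Geometric Function Field). *If $X$ has genus at least $2$, there is a unique field isomorphism $\alpha:\overline K\xrightarrow{\sim}\overline L$ that carries each place $x$ to the place $\phi(x)$.*

*Proof.* The condition on $\alpha$ means that $\operatorname{div}\alpha(f)=\phi(\operatorname{div}f)$ for all $f\in\overline K^\times$. We use the following observation.

$(*)$ *A nonconstant function $h$ is determined by $\operatorname{div}h$ and $\operatorname{div}(h-1)$.*

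Indeed, the first divisor determines $h$ up to a scalar, and a zero of $h-1$ fixes the scalar. Since every constant is a difference of nonconstant functions, $(*)$ proves the uniqueness of $\alpha$.

For existence, factor $\pi_n$ as a relative Frobenius morphism of degree $p^{m_n}$ followed by a separable morphism. By Lemma 2.3, the source and target of the separable morphism have the same genus, which is at least $2$. By the Hurwitz formula its degree is one. Thus $\psi_n(\overline K)=\overline L^{\,p^{m_n}}$, the map $\pi_n$ is bijective on points, and

$$\alpha_n:\overline K\xrightarrow{\sim}\overline L,\qquad f\mapsto\psi_n(f)^{1/p^{m_n}},$$

is a field isomorphism that carries each place $x$ to $\pi_n^{-1}(x)$.

Let $f\in\overline K$ be nonconstant. Lemma 4.2, applied to finitely many points, shows that for $n\gg0$

$$\operatorname{div}\alpha_n(f)=\phi(\operatorname{div}f),\qquad\operatorname{div}(\alpha_n(f)-1)=\phi(\operatorname{div}(f-1)).$$

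By $(*)$, the element $\alpha_n(f)$ is independent of $n$ for $n\gg0$. Taking differences, the same holds for constant $f$. The eventual values define a field homomorphism $\alpha$ with $\operatorname{div}\alpha(f)=\phi(\operatorname{div}f)$. The same argument shows that $\alpha_n^{-1}(g)$ stabilizes for each $g\in\overline L$, so $\alpha$ is surjective. $\square$

*Proof of Theorem 4.1.* Consider the finite Galois subextensions $K'/K$ of $\tilde K/K$ of genus at least $2$. One of them is $K(\mu_\ell,f^{1/\ell})$, where $f\in K$ has at least five simple zeros, by the Hurwitz formula. Every larger finite Galois subextension is another. So these fields form a directed family with union $\tilde K$.

Given such a $K'$, put $U=\operatorname{Gal}(\tilde K/K')$, and let $L'$ be the fixed field of $\sigma(U)$. The groups $U$ and $\sigma(U)$ are $G_{K'}^{(\Sigma_X)}$ and $G_{L'}^{(\Sigma_Y)}$, so all of the above applies to $\sigma|_U$. The bijection of places attached to $\sigma|_U$ is again $\tilde\phi$, because $\sigma(D_{\tilde x}\cap U)=D_{\tilde\phi(\tilde x)}\cap\sigma(U)$. Lemma 4.3, whose statement does not involve $\iota$, therefore gives a unique isomorphism

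$$\alpha_{K'}:K'\bar k\xrightarrow{\sim}L'\bar l$$

that is *compatible with $\tilde\phi$*, in the sense that it carries the place below $\tilde x$ to the place below $\tilde\phi(\tilde x)$ for every $\tilde x$.

For $\gamma\in\Pi_K$, the isomorphism $\sigma(\gamma)^{-1}\circ\alpha_{K'}\circ\gamma$ is also compatible with $\tilde\phi$, by Lemma 2.1. It thus equals $\alpha_{K'}$, which means that $\alpha_{K'}$ is $\sigma$-equivariant.

If $K''\supset K'$ is another field of the family, take invariants under $U\cap\Delta_K$ and use Lemma 2.2. This shows that $\alpha_{K''}$ restricts to an isomorphism $K'\bar k\xrightarrow{\sim}L'\bar l$. The restriction is compatible with $\tilde\phi$, so it is $\alpha_{K'}$. Hence the $\alpha_{K'}$ glue to a $\sigma$-equivariant isomorphism $\tilde\alpha:\tilde K\xrightarrow{\sim}\tilde L$. Taking invariants under $\Pi_K$ gives $\tilde\alpha(K)=L$.

Finally, let $\tilde\alpha':\tilde K\xrightarrow{\sim}\tilde L$ be any $\sigma$-equivariant isomorphism. It maps each $K'\bar k$ onto $L'\bar l$. It carries a place $\tilde x$ to a place with decomposition group $\sigma(D_{\tilde x})$, which must be $\tilde\phi(\tilde x)$ by Proposition 1.1. So $\tilde\alpha'$ restricts to $\alpha_{K'}$ for every $K'$, and $\tilde\alpha'=\tilde\alpha$. $\square$
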